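\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\lss}{\mathsf{lss}}
\newcommand{\lbp}{\mathsf{lbp}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Xbad}{X_{\mathrm{bad}}}

\title{Secret Sharing on Graphs Beyond the Erd\H{o}s--Pyber Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A secret sharing scheme for a graph gives each vertex a share, so that every edge can recover the secret and no independent set learns anything about it. Since the 1990s, the best bound on the share size for arbitrary $n$-vertex graphs has been $O(n/\lg n)$. It follows from the Erd\H{o}s--Pyber theorem on biclique partitions. Krapivin, Przybocki, Sanhueza-Matamala, and Subercaseaux (2025) found the optimal constant in that theorem, so biclique partitions can give nothing better.

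We show that $n/\lg n$ is not the right order for secret sharing. Every $n$-vertex graph has a perfect linear scheme, over every finite field, in which each share consists of at most $n/(\lg n)^{3-o(1)}$ field elements. For each fixed $d$, we deduce the bound $n^{d-1}/(\lg n)^{3-o(1)}$ for all $d$-uniform hypergraphs.

The proof replaces biclique partitions by a linear-algebraic relaxation. We partition the graph into pieces that admit no density increment. An argument in the style of Kelley and Meka shows that the large independent sets of each piece nearly fit into a short list of small containers. This lets us run Lupanov's construction with parts of size $(\lg n)^{3-o(1)}$ instead of $\lg n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

In 1979, Blakley~\cite{Bla} and Shamir~\cite{Sha} showed how to distribute a secret among $n$ parties so that any $d$ of them can recover it, while smaller groups learn nothing. The problem becomes much harder when only some groups of size $d$ are allowed to recover the secret, and it is poorly understood even for $d=2$. In that case the allowed pairs form a graph $G$. A simple solution treats each edge separately: one endpoint gets a random value $r$, and the other gets $s-r$, where $s$ is the secret. A vertex may then receive $n-1$ values. However, the same $r$ can serve all the edges of a \emph{biclique} (a complete bipartite subgraph). Given a partition of $G$ into bicliques, each vertex needs just one value for each biclique that contains it.

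More precisely, let $\F$ be a finite field and $H$ a graph or hypergraph. In a \emph{linear scheme} for $H$, a dealer holds a secret $s\in\F$ and independent uniform elements of $\F$. Each vertex receives a list of linear combinations of these, its \emph{share}. The shares of any edge must determine $s$. For any vertex set containing no edge, the joint distribution of its shares must not depend on $s$. Let $\lss_d(n)$ be the least integer such that every $n$-vertex $d$-uniform hypergraph has, over every finite field, a linear scheme with shares of at most that length. Write $\lss(n):=\lss_2(n)$.

Let $\lbp(n)$ be the least integer such that every $n$-vertex graph has a biclique partition with each vertex in at most that many bicliques. The argument above gives $\lss(n)\le\lbp(n)$. Bounds on the total size of such partitions go back to Lupanov~\cite{Lup}, Chung, Erd\H{o}s, and Spencer~\cite{CES}, and Bublitz~\cite{Bub}. Erd\H{o}s and Pyber~\cite{EP} proved that $\lbp(n)=O(n/\lg n)$.\footnote{We write $\lg$ for the logarithm in base $2$.} Motivated by secret sharing, Csirmaz, Ligeti, and Tardos~\cite{CLT} improved the constant and extended the result to hypergraphs. Krapivin, Przybocki, Sanhueza-Matamala, and Subercaseaux recently found the exact asymptotics.

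\begin{theorem}[\cite{KPSS}]\label{thm:KPSS}
We have $\lbp(n)=(\frac12+o(1))\frac{n}{\lg n}$. For fixed $d$, the analogous quantity for partitions of $d$-uniform hypergraphs into complete $d$-partite hypergraphs is $(\frac1{d!}+o(1))\frac{n^{d-1}}{\lg n}$.
\end{theorem}

Csirmaz, Ligeti, and Tardos also showed that the order $n^{d-1}/\lg n$ remains necessary for fractional covers by arbitrary complete multipartite hypergraphs. They concluded that a better bound for secret sharing would need different ideas. Much smaller shares are possible for very dense graphs~\cite{BFM} and for almost all graphs~\cite{BF}. To our knowledge, however, no bound of the form $o(n/\lg n)$ was known for all graphs, even allowing nonlinear schemes or amortization over long secrets. Our main theorem gives such a bound.

\begin{theorem}\label{thm:main}
We have $\lss(n)\le n/(\lg n)^{3-o(1)}$. More precisely,
\[
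\lss(n)\le \frac{n}{\lg^3 n}\cdot 2^{O(\sqrt{\lg\lg n}\,\cdot\,\lg\lg\lg n)}.
\]
\end{theorem}

Over $\F_2$, this bounds the number of bits per share for a one-bit secret. By repetition, it also bounds the ratio of share length to secret length for secrets of any length. In Section~\ref{sec:hyper} we deduce the same saving, a factor of $(\lg n)^{2-o(1)}$ over Theorem~\ref{thm:KPSS}, for hypergraphs.

\begin{corollary}\label{cor:hyper}
For every fixed $d\ge2$, we have $\lss_d(n)\le n^{d-1}/(\lg n)^{3-o(1)}$.
\end{corollary}

We do not obtain a polynomial saving. Whether every graph has a scheme with shares of size $n^{1-\Omega(1)}$ remains open.

Let us explain where the three logarithms come from. It suffices to treat a bipartite graph with sides $X$ and $Y$. An independent set is then a pair $(S,T)$, with $S\subseteq X$ and $T\subseteq Y$, spanning no edge. We call such a pair a \emph{hole}.

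Section~\ref{sec:separators} recasts the problem in terms of \emph{separators}. In this language, Lupanov's construction splits $Y$ into buckets of size $b$. A vertex of $X$ pays once per bucket, and a vertex of $Y$ pays once for each possible intersection of $T$ with its bucket. There are $2^b$ such intersections, so $b$ can be about $\lg n$. This is the first logarithm. We could afford larger buckets if only about $\lg n$ vertices of each bucket mattered for any one hole.

Section~\ref{sec:spread} partitions the graph into \emph{spread} pieces. In such a piece, either $S$ is very sparse or $T$ has density at most about $1/\lg n$. The first case can be handled by interpolation, and the second case gives the second logarithm.

Section~\ref{sec:containers} proves that, in the second case, $T$ nearly lies in one of a short list of containers, each of density about $1/\lg n$. In Section~\ref{sec:construction}, we partition $X$ separately for each container, so that only about a $1/\lg n$ fraction of the container matters to a given vertex and hole. This is the third logarithm. All containers use the same buckets, so the number of containers affects only lower-order terms.

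\section{From bicliques to separators}\label{sec:separators}

Fix a finite field $\F$. Let $G=(X\sqcup Y,E)$ be a bipartite graph, and let $G(x,y)\in\{0,1\}$ indicate whether $xy\in E$. We write $E(v)$ for the set of edges at a vertex $v$, and $N(A)$ for the set of vertices with a neighbor in $A$.

\begin{definition}
A \emph{separator} for a hole $(S,T)$ is a function $f\colon E\to\F$ that equals $0$ on all edges meeting $S$ and $1$ on all edges meeting $T$. A family $\mathcal F$ of functions $E\to\F$ is \emph{separating} if it contains a separator for every hole. The \emph{load} of a vertex $v$ in a family $\mathcal F$ is the dimension of the span of $\{f|_{E(v)}:f\in\mathcal F\}$.
\end{definition}

This is a form of the standard dual description of span programs~\cite{KW,Gal}. We need only the following direction.

\begin{lemma}\label{lem:scheme}
If $G$ has a separating family with all loads at most $c$, then $G$ has a linear scheme with shares of length at most $c+1$.
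\end{lemma}
\begin{proof}
The dealer chooses $(\rho_f)_{f\in\mathcal F}$ uniformly subject to $\sum_f\rho_f=s$, and sets $\Phi:=\sum_f\rho_f f$. Each $x\in X$ receives $\Phi|_{E(x)}$, and each $y\in Y$ receives $(s-\Phi)|_{E(y)}$. Each share lies in a fixed space of dimension at most $c+1$, so it can be given by that many coordinates.

The endpoints of an edge recover $s$ by adding their values at that edge. Now let $f\in\mathcal F$ be a separator for a hole $(S,T)$. Adding $a\in\F$ to $\rho_f$ is a bijection from the dealer's choices for $s$ to those for $s+a$. It leaves every share in $S\cup T$ unchanged, which proves privacy.
\end{proof}

Two observations show that separating families relax biclique partitions. First, a biclique has a separating family with loads at most $1$: in any hole, $S$ or $T$ is empty, so the constant functions suffice. Second, loads are subadditive. If $E$ is partitioned into subgraphs with separating families, we can separate a hole in each subgraph and glue the functions together. The load of a vertex is then at most the sum of its loads in the subgraphs.

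We will also use the following version of the Gilbert--Varshamov argument.

\begin{lemma}\label{lem:interp}
Let $A$ be a set of size at most $n$, and let $t\ge1$ be an integer. There is a space $V\subseteq\F^A$ of dimension at most $t\lg(2n)$ with the following property. Whenever $a\in A'\subseteq A$ and $|A'|\le t$, some function in $V$ equals $1$ at $a$ and $0$ on $A'\setminus\{a\}$.
\end{lemma}
\begin{proof}
Let $r:=\lfloor t\lg(2n)\rfloor$. We choose vectors $v_a\in\{0,1\}^r\subseteq\F^r$ one at a time, each outside the span of every set of at most $t-1$ earlier vectors. A subspace of dimension $j$ projects injectively to some $j$ coordinates, so it contains at most $2^j$ vectors of $\{0,1\}^r$. Hence at most $(2n)^{t-1}<2^r$ choices are excluded at each step. Any set of at most $t$ of the chosen vectors is linearly independent, so we can take $V:=\{a\mapsto z\cdot v_a: z\in\F^r\}$.
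\end{proof}

\section{Decomposition into spread graphs}\label{sec:spread}

From now on, $n$ is larger than a suitable absolute constant. We use the parameters
\[
\lambda:=\lceil\lg\lg n\rceil,\qquad h:=\lceil\sqrt\lambda\,\rceil,\qquad w:=(10\lambda)^{h+2},\qquad D:=\left\lfloor\frac{\lg n}{\lambda^2}\right\rfloor,
\]
\[
\varepsilon:=\frac{3\lambda}{D},\qquad \delta:=2^{-4\lambda},\qquad b:=\left\lfloor\frac{D^3}{w^4}\right\rfloor.
\]
Thus $w=(\lg n)^{o(1)}$, $D=(\lg n)^{1-o(1)}$, and $b=(\lg n)^{3-o(1)}$. We will often use, without comment, that for every constant $c$,
\[
\lg n\le2^\lambda,\qquad \lambda^c=o(w),\qquad w^c=o(D),\qquad 2^{\lambda D}=n^{o(1)},\qquad b=o(\lg^3n).
\]

For nonempty $X'\subseteq X$ and $Y'\subseteq Y$, let $\den(X',Y')$ be the fraction of pairs in $X'\times Y'$ that are edges. We abbreviate $\den(X',\{y\})$ to $\den(X',y)$.

\begin{definition}
A bipartite graph $(X\sqcup Y,E)$ with density $p:=\den(X,Y)$ is \emph{spread} if, for all nonempty $X'\subseteq X$ and $Y'\subseteq Y$,
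\begin{equation}\label{eq:spread}
\den(X',Y')\le p\left(\frac{|X||Y|}{|X'||Y'|}\right)^{\varepsilon}.
\end{equation}
It is a \emph{piece} if, in addition, $p\ge2^{-3\lambda}$, $n^{1/3}\le|X|\le n$, and $2^D\le|Y|\le2^{2D}$.
\end{definition}

In a piece, applying \eqref{eq:spread} to $X\setminus\{x\}$ and $Y$ gives
\[
|E|-\deg(x)\le|E|\,(1-1/|X|)^{1-\varepsilon}\le|E|\,\bigl(1-(1-\varepsilon)/|X|\bigr).
\]
The same argument applies on the other side. Therefore, for all $x\in X$ and $y\in Y$,
\begin{equation}\label{eq:mindeg}
\deg(x)\ge(1-\varepsilon)p|Y|\qquad\text{and}\qquad\deg(y)\ge(1-\varepsilon)p|X|.
\end{equation}

Sections~\ref{sec:containers} and~\ref{sec:construction} prove the following statement.

\begin{theorem}\label{thm:piece}
Every piece has a separating family in which each $x\in X$ has load at most $2|Y|/b$ and each $y\in Y$ has load at most $2|X|/b$.
\end{theorem}

Let us first see why this suffices. We extract pieces by a standard density increment argument (compare \cite{PRR,AFKLM}), working in stages so that no vertex is overloaded.

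\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a graph on $[n]$, form a bipartite graph on two copies of $[n]$. For each edge $\{u,v\}$ with $u<v$, join the left copy of $u$ to the right copy of $v$. The two copies of an independent set form a hole. So a scheme for the bipartite graph gives one for the original graph, with each party taking the shares of both its copies. By Lemma~\ref{lem:scheme}, it remains to bound the loads in the bipartite graph.

Let $n_0:=\lceil\sqrt n\,\rceil$. We remove edges in stages $i=1,\dots,3\lambda$, maintaining that all degrees are at most $2^{-i}n$ after stage $i$.

In stage $i$, suppose there are a left set $X_0$ of size $n_0$ and a right set $Y_0$ of size $2^{2D}$ with $\den(X_0,Y_0)\ge2^{-i}$ in the current graph. Choose nonempty $X\subseteq X_0$ and $Y\subseteq Y_0$ maximizing $\den(X,Y)(|X||Y|)^\varepsilon$. The current edges between $X$ and $Y$ form a spread graph of density at least $2^{-i}$. Since this density is at most $1$, we also have
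\[
\frac{|X||Y|}{|X_0||Y_0|}\ge 2^{-i/\varepsilon}\ge2^{-D}.
\]
Hence these edges form a piece. Remove them, and repeat for as long as possible.

At that point, fewer than $n_0$ left vertices have degree greater than $2^{-i}n$. Otherwise, we could take $n_0$ of them as $X_0$, and take as $Y_0$ the $2^{2D}$ right vertices with the most neighbors in $X_0$. Likewise, fewer than $2^{2D}\le n_0$ right vertices have such a degree. We end the stage by removing the edges at these vertices as at most $2n_0$ edge-disjoint stars.

Fix a vertex $v$. Its degree at the start of stage $i$ is at most $2^{1-i}n$. By \eqref{eq:mindeg}, each piece of that stage containing $v$ joins it to at least a $2^{-i-1}$ fraction of the opposite side of the piece. The sizes of these opposite sides therefore sum to at most $4n$. By Theorem~\ref{thm:piece}, these pieces contribute at most $8n/b$ to the load of $v$. Each star is a biclique, and so is each edge left at the end. The total load of $v$ is thus at most
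\[
3\lambda\left(\frac{8n}{b}+2n_0\right)+2^{-3\lambda}n=O\!\left(\frac{\lambda^7w^4\,n}{\lg^3n}\right).
\]
Since $\lg w=O(\sqrt\lambda\lg\lambda)$, the theorem follows.
\end{proof}

\section{Containers for large holes}\label{sec:containers}

In this section and the next, $G=(X\sqcup Y,E)$ is a fixed piece of density $p$. For $P\subseteq X$, define
\[
Q(P):=\{y\in Y:|N(y)\cap P|\le2^{-w}|X|\}.
\]
We will later enclose each hole in a pair $(P,Q(P))$. The next theorem describes these pairs when $P$ is not too small.

\begin{theorem}\label{thm:containers}
There is a list $\cU$ of at most $2^w$ subsets of $Y$, with an integer $t_U\ge1$ for each $U\in\cU$, such that:
\begin{enumerate}
\item $|U|\le(w/D)|Y|$ for every $U\in\cU$;
\item $\sum_{U\in\cU}t_U\le2^{1-5\lambda}|Y|$;
\item for every $P\subseteq X$ with $|P|\ge\delta|X|$, some $U\in\cU$ satisfies $|Q(P)\setminus U|\le t_U$.
\end{enumerate}
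\end{theorem}

Note that the second item bounds the errors summed over the whole list. This will let us repair the errors of each container separately.

Put $K:=16^h$ and $\theta:=1/(100K)$, so that $K^h\ge1/\delta$. Call $Z\subseteq X$ \emph{large} if $|Z|\ge\delta^h|X|$. Our containers will have the form
\[
U(Z):=\{y\in Y:\den(Z,y)<(1-\theta)p\}.
\]

\begin{lemma}\label{lem:small}
If $Z$ is large, then $|U(Z)|\le(w/D)|Y|$.
\end{lemma}
\begin{proof}
Let $u:=|U(Z)|/|Y|$. We have $(|X|/|Z|)^\varepsilon\le2^{4\lambda h\varepsilon}\le1+4\lambda h\varepsilon$. Bound $\den(Z,Y)$ from below by \eqref{eq:mindeg}, and bound the number of edges between $Z$ and $Y\setminus U(Z)$ by \eqref{eq:spread}. This gives
\[
1-\varepsilon\le\frac{\den(Z,Y)}p\le(1-\theta)u+(1+4\lambda h\varepsilon)(1-u)^{1-\varepsilon}\le1+4\lambda h\varepsilon-(\theta-\varepsilon)u.
\]
As $\varepsilon\le\theta/2$, we get $u\le2\varepsilon(4\lambda h+1)/\theta=600K\lambda(4\lambda h+1)/D\le w/D$.
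\end{proof}

The next lemma says that if $U(Z)$ fails as a container for many sets $P$, then two of them are strongly correlated inside $Z$. Its proof adapts the moment and spectral positivity argument of Kelley and Meka~\cite{KM}, in the form for graphs due to Kelley, Lovett, and Meka~\cite{KLM}.

\begin{lemma}\label{lem:packing}
Let $Z$ be large, and let $q$ be an even integer with $10\le q\le w$. Suppose that $P_1,\dots,P_M\subseteq X$ satisfy
\begin{equation}\label{eq:escape}
|P_i\cap Z|\ge\delta|Z|\qquad\text{and}\qquad|Q(P_i)\setminus U(Z)|>2^{-q}|Y|
\end{equation}
for all $i$, and
\begin{equation}\label{eq:uncorrelated}
|P_i\cap P_j\cap Z|\cdot|Z|\le K\,|P_i\cap Z|\cdot|P_j\cap Z|
\end{equation}
for all $i\ne j$. Then $M<\delta^{-q}$.
\end{lemma}
\begin{proof}
Let $Y':=Y\setminus U(Z)$. By Lemma~\ref{lem:small}, $|Y'|\ge|Y|/2$. We work with real functions on $Z$ and the inner product $\langle\varphi,\psi\rangle:=\E_{x\in Z}\,\varphi(x)\psi(x)$. For $i\in[M]$ and $y\in Y'$, define the mean-zero functions
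\[
\varphi_i:=\frac{|Z|}{|P_i\cap Z|}\mathbf 1_{P_i}-1,\qquad\psi_y:=\frac{\mathbf 1_{N(y)}}{\den(Z,y)}-1.
\]
Let $\xi:=\langle\psi_y,\psi_{y'}\rangle$, where $y,y'\in Y'$ are independent and uniform.

\begin{claim}\label{claim:moment}
We have $\E[\xi^q]\le(5\theta)^q$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:moment}]
Fix $y\in Y'$ and put $Z_y:=N(y)\cap Z$. Then $|X|/|Z_y|\le2/(p\delta^h)\le2^{w-1}$, and
\[
\xi+1=\frac{\den(Z_y,y')}{\den(Z,y')}\le\frac2p.
\]
Let $Y_1$ be the set of $y'\in Y'$ for which $\xi>4\theta$. If $Y_1$ is nonempty, then
\[
\den(Z_y,Y_1)\ge(1+4\theta)(1-\theta)p\ge2^\theta p.
\]
By \eqref{eq:spread}, this forces $|Y_1|\le2^{w-1-\theta/\varepsilon}|Y|$. Since $\theta/\varepsilon=D/(300K\lambda)\ge D/w$, we conclude that $\prob[\xi>4\theta]\le2^{w-D/w}$. Writing $\xi_+:=\max\{\xi,0\}$, we obtain
\[
\E[\xi_+^{q+1}]\le(4\theta)^{q+1}+(2/p)^{q+1}2^{w-D/w}\le2(4\theta)^{q+1}.
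\]
The last step uses $(2\theta p)^{-(q+1)}\le2^{w(w+1)}$ and $w^3=o(D)$.

On the other hand, $\E[\xi^{q+1}]=\|\E_y\,\psi_y^{\otimes(q+1)}\|^2\ge0$. As $q+1$ is odd,
\[
\E[|\xi|^{q+1}]=2\,\E[\xi_+^{q+1}]-\E[\xi^{q+1}]\le4(4\theta)^{q+1}\le(5\theta)^{q+1}.
\]
The claim follows because the $L^q$ norm of $\xi$ is at most its $L^{q+1}$ norm.
\end{proof}

Suppose now that $M\ge\delta^{-q}$, and let $i,j\in[M]$ be independent and uniform. By \eqref{eq:uncorrelated}, we have $-1\le\langle\varphi_i,\varphi_j\rangle\le K$ when $i\ne j$. Also, $\langle\varphi_i,\varphi_i\rangle\le1/\delta$. Thus
\[
\E_{i,j}\langle\varphi_i,\varphi_j\rangle^q\le K^q+\delta^{-q}/M\le2K^q.
\]
If $y\in Q(P_i)\cap Y'$, then
\[
\langle\varphi_i,\psi_y\rangle+1=\frac{|N(y)\cap P_i\cap Z|}{|P_i\cap Z|\,\den(Z,y)}\le\frac{2^{-w}}{\delta^{h+1}p/2}\le\frac12.
\]
By \eqref{eq:escape}, a uniform $y\in Y'$ lies in $Q(P_i)$ with probability at least $2^{-q}$. Since $q$ is even, the Cauchy--Schwarz inequality and Claim~\ref{claim:moment} give
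\begin{align*}
4^{-q}\le\E_{i,y}\langle\varphi_i,\psi_y\rangle^q
&=\bigl\langle\E_i\,\varphi_i^{\otimes q},\ \E_y\,\psi_y^{\otimes q}\bigr\rangle\\
&\le\bigl(\E_{i,j}\langle\varphi_i,\varphi_j\rangle^q\cdot\E[\xi^q]\bigr)^{1/2}
\le\bigl(2(5K\theta)^q\bigr)^{1/2}=\sqrt2\cdot20^{-q/2}.
\end{align*}
This says that $(5/4)^q\le2$, which is false for $q\ge10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
Let $q_i:=(10\lambda)^{i+1}$ for $0\le i\le h$. We build a tree of subsets of $X$ with root $X$, in which each node $Z$ at depth $i$ satisfies $|Z|\ge\delta^i|X|$. Say that a set $P$ \emph{escapes} such a node if it satisfies \eqref{eq:escape} with $q=q_i$. For a node $Z$ at depth $i<h$, take a maximal family $P_1,\dots,P_M$ of distinct escaping sets satisfying \eqref{eq:uncorrelated}. The children of $Z$ are the sets $Z\cap P_j$. By Lemma~\ref{lem:packing}, there are at most $2^{4\lambda q_i}$ of them.

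For each node $Z$ at depth $i$, put $U=U(Z)$ on the list, with $t_U:=\lfloor2^{-q_i}|Y|\rfloor\ge1$. The first item is Lemma~\ref{lem:small}. Since $4\lambda\sum_{j<i}q_j\le q_i/2$, there are at most $2^{q_i/2}$ nodes at depth $i$. Hence the list has at most $2^{q_h}\le2^w$ entries, and
\[
\sum_{U\in\cU}t_U\le\sum_{i=0}^h2^{-q_i/2}|Y|\le2^{1-5\lambda}|Y|.
\]

For the third item, let $|P|\ge\delta|X|$, and walk down from the root. Suppose that $P$ has relative density $\sigma\ge\delta$ in the current node $Z$. If $P$ does not escape $Z$, then $U(Z)$ is the desired container. Suppose that it escapes and that $Z$ has depth less than $h$. By maximality, either $P$ is one of the $P_j$, or it violates \eqref{eq:uncorrelated} together with some $P_j$. In both cases, $P$ has relative density at least $\min\{1,K\sigma\}$ in the child $Z\cap P_j$, and we move there.

If we reach a node $Z$ at depth $h$, then $Z\subseteq P$, because $K^h\delta\ge1$. Every $y\in Q(P)$ then has $\den(Z,y)\le2^{-w}\delta^{-h}<p/2$. So $Q(P)\subseteq U(Z)$, and we are done.
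\end{proof}

\section{Separators for spread graphs}\label{sec:construction}

We now prove Theorem~\ref{thm:piece}. Fix the list $\cU$ from Theorem~\ref{thm:containers}, and put
\[
\gamma:=w^3/D,\qquad\eta:=2^{-2w},\qquad k:=10D,\qquad m:=2^{4w}.
\]
We use one standard tail bound. If $\zeta$ is a sum of independent indicator variables and $t\ge6\,\E[\zeta]$ is a positive integer, then
\begin{equation}\label{eq:tail}
\prob[\zeta\ge t]\le(e\,\E[\zeta]/t)^t\le2^{-t}.
\end{equation}

\subsection{Classes and buckets}

For each container $U$, we partition $X$ into \emph{classes}. Each class $C$ divides $U$ into two parts. Every vertex of $C$ has few neighbors in one part, while every sizable subset of $C$ dominates nearly all of the other.

\begin{lemma}\label{lem:classes}
For each $U\in\cU$, there is a partition of $X$ into at most $2^D$ classes $C$, each with a set $U_C\subseteq U$, such that:
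\begin{enumerate}
\item[(a)] every $x\in C$ has at most $\gamma|U|$ neighbors in $U\setminus U_C$;
\item[(b)] for every $C'\subseteq C$ with $|C'|\ge\eta|C|$, at most $\gamma|U|$ vertices $y\in U_C$ have $\den(C',y)\le\gamma/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the single pair $(C,U_C)=(X,U)$. We maintain that every $x\in C$ has at most $\gamma|U\setminus U_C|$ neighbors in $U\setminus U_C$, which implies (a).

Suppose that (b) fails for some $C'\subseteq C$, and let $R\subseteq U_C$ be the corresponding set of more than $\gamma|U|$ vertices. By Markov's inequality, the set $C''$ of vertices of $C'$ with at most $\gamma|R|$ neighbors in $R$ has size at least $|C'|/2\ge\eta|C|/2$. Replace $(C,U_C)$ by the \emph{new pair} $(C'',U_C\setminus R)$ and the \emph{remainder} $(C\setminus C'',U_C)$, discarding the remainder if its class is empty. This preserves the invariant. Repeat until (b) holds for all pairs.

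A pair and its successive remainders are split at most $L:=1+2\eta^{-1}\ln n$ times, since each split shrinks the remainder by a factor of $1-\eta/2$. Along any branch of the process, we pass to a new pair fewer than $1/\gamma$ times, since each such step removes more than $\gamma|U|$ vertices from $U_C$. The process therefore ends with at most $(L+1)^{1/\gamma}\le2^{3w/\gamma}\le2^D$ classes.
\end{proof}

Fix these partitions. Next we choose one partition of $Y$ that works for all containers and classes at once. The proof uses the fingerprint idea of Kleitman and Winston~\cite{KlW}.

\begin{lemma}\label{lem:buckets}
There are a partition of $Y$ into at most $\lceil|Y|/b\rceil$ buckets and a set $\Xbad\subseteq X$ of size at most $2^{-D}|X|$ with the following properties. For every $U\in\cU$, every class $C$ of $U$, and every bucket $B$:
\begin{enumerate}
\item[(i)] $|B|\le6b$;
\item[(ii)] every $x\in C\setminus\Xbad$ has at most $k$ neighbors in $B\cap(U\setminus U_C)$;
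\item[(iii)] every $A\subseteq B\cap U_C$ with $|C\setminus N(A)|\ge\eta|C|$ satisfies $|A|\le2k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each vertex of $Y$ into one of $\lceil|Y|/b\rceil\le2^{2D}$ buckets, independently and uniformly. A given vertex lands in a given bucket with probability at most $b/|Y|$. By \eqref{eq:tail}, property (i) fails with probability at most $2^{2D-6b}=o(1)$.

Call a set $R\subseteq Y$ \emph{thin} if $|R|\le(w^4/D^2)|Y|$. Every set of size at most $\gamma|U|$ is thin. For a fixed thin set $R$ and a fixed bucket $B$, we have $\E|R\cap B|\le D$, so
\begin{equation}\label{eq:thin}
\prob[|R\cap B|\ge k]\le2^{-10D}.
\end{equation}

Let $\Xbad$ consist of the vertices $x$ for which the bound in (ii) fails for some $U$ and $B$. By Lemma~\ref{lem:classes}(a) and \eqref{eq:thin}, each $x$ is in $\Xbad$ with probability at most $2^{w+2D-10D}$. By Markov's inequality, $|\Xbad|\le2^{-D}|X|$ with probability $1-o(1)$.

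For (iii), let $r:=\lfloor4D/w^2\rfloor$. Given $U$ and $C$, call $A_0\subseteq U_C$ a \emph{fingerprint} if $|A_0|\le r$ and $|C\setminus N(A_0)|\ge\eta|C|$. For a fingerprint, the set
\[
R(A_0):=\{y\in U_C\setminus A_0:\den(C\setminus N(A_0),y)\le\gamma/2\}
\]
is thin by Lemma~\ref{lem:classes}(b), and it does not depend on the buckets. The events $A_0\subseteq B$ and $|R(A_0)\cap B|\ge k$ are independent. The probability that both hold for some $U,C,B,A_0$ is therefore at most
\[
2^{w+3D}\sum_{j\le r}\binom{|Y|}{j}\left(\frac b{|Y|}\right)^j2^{-10D}\le2^{w-7D}(b+1)^r=o(1),
\]
since $(b+1)^r\le2^{3\lambda r}\le2^D$. Fix buckets for which none of the above failures occurs.

Let $A$ be as in (iii). Starting from $A_0=\varnothing$, repeatedly add a vertex $y\in A$ with $\den(C\setminus N(A_0),y)>\gamma/2$, while one exists. Each step shrinks $C\setminus N(A_0)$ by a factor of $1-\gamma/2$, and this set always contains $C\setminus N(A)$. So there are at most $(2/\gamma)\ln(1/\eta)\le4D/w^2$ steps. At the end, $A_0\subseteq B$ is a fingerprint and $A\setminus A_0\subseteq R(A_0)\cap B$. Hence $|A|\le r+k\le2k$.
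\end{proof}

\subsection{Sparse holes}

Say that a hole $(S,T)$ is \emph{$\alpha$-sparse on} $C\subseteq X$ if some $F\subseteq T$ with $|F|\le2^w$ satisfies $|C\setminus N(F)|<\alpha|C|$. Since $S\cap C\subseteq C\setminus N(F)$, the set $F$ is a short certificate that $S\cap C$ is small. We handle such holes with a variant of the linear protocols for conditional disclosure of secrets~\cite{GKW,ABNP}.

\begin{lemma}\label{lem:sparse}
Let $C\subseteq X$ be nonempty, and let $\alpha\in\{\delta,\eta\}$. There is a family of functions on the edges between $C$ and $Y$ that contains a separator for $(S\cap C,T)$ whenever $(S,T)$ is a hole that is $\alpha$-sparse on $C$. In this family, each $x\in C$ has load at most $6m+1$, and each $y\in Y$ has load at most $1+6\alpha(|C|+m)\lg(2n)$.
\end{lemma}
\begin{proof}
Put each vertex of $C$ into one of $\lceil|C|/m\rceil$ blocks, independently and uniformly. Let $t:=6\alpha m$, which is an integer of size at least $6\cdot2^{2w}$. There are at most $2^{3D2^w}$ sets $F\subseteq Y$ with $|F|\le2^w$, and
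\[
n\,2^{-6m}+n\,2^{3D2^w}\,2^{-t}<1.
\]
By \eqref{eq:tail}, we can therefore fix blocks of size at most $6m$ such that, whenever $|F|\le2^w$ and $|C\setminus N(F)|<\alpha|C|$, each block has at most $t$ vertices in $C\setminus N(F)$. For each block $J$, let $V_J\subseteq\F^J$ be the space given by Lemma~\ref{lem:interp} for this $t$.

Let $(S,T)$ be $\alpha$-sparse on $C$. Then $|S\cap J|\le t$ for each block $J$. For $x'\in S\cap J$, choose $\chi_{x'}\in V_J$ equal to $1$ at $x'$ and $0$ on the rest of $S\cap J$. For an edge $xy$ with $x\in J$, define
\[
f(x,y):=1-\sum_{x'\in S\cap J}\chi_{x'}(x)\,G(x',y).
\]
If $x\in S$, then $f(x,y)=1-G(x,y)=0$. If $y\in T$, then every term of the sum vanishes, so $f(x,y)=1$.

For fixed $x\in J$, the function $f(x,\cdot)$ lies in the span of the constant function and the functions $G(x',\cdot)$ with $x'\in J$. For fixed $y$, the function $f(\cdot,y)$ lies in the span of the constant function and $\bigoplus_JV_J$. This span has dimension at most $1+(|C|/m+1)\,t\lg(2n)$, as required.
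\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm:piece}]
Fix the buckets and the set $\Xbad$ from Lemma~\ref{lem:buckets}, and let $B(y)$ denote the bucket of $y$. Fix the family from Lemma~\ref{lem:sparse} for $C=X$ and $\alpha=\delta$. Also fix such a family with $\alpha=\eta$ for each class $C$ of each container. Finally, for each $U\in\cU$, apply Lemma~\ref{lem:interp} to $Y\setminus U$ with $t=t_U$. Extend the resulting functions by zero on $U$, and call this space $V_U$. None of these choices depends on a hole.

Now let $(S,T)$ be a hole. Starting from $F=\varnothing$, repeatedly add to $F$ a vertex of $T$ with more than $2^{-w}|X|$ neighbors in $X\setminus N(F)$, while one exists. At the end, $|F|\le2^w$, and the set $P:=X\setminus N(F)$ satisfies $T\subseteq Q(P)$.

If $|P|<\delta|X|$, then the hole is $\delta$-sparse on $X$, and we use the separator from Lemma~\ref{lem:sparse}. Otherwise, Theorem~\ref{thm:containers} gives a container $U$ with $|T\setminus U|\le t_U$. We define the separator on the edges at each class $C$ of $U$ separately, distinguishing two cases.

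\begin{enumerate}
\item (\textbf{Sparse class}) Some bucket $B$ has $|C\setminus N(T\cap B\cap U_C)|<\eta|C|$. Since $|B|\le6b\le2^w$, the hole is $\eta$-sparse on $C$. We use the separator from Lemma~\ref{lem:sparse}.

\item (\textbf{Dense class}) There is no such bucket. Then, by Lemma~\ref{lem:buckets}(iii),
\begin{equation}\label{eq:trace}
|T\cap B\cap U_C|\le2k\qquad\text{for every bucket }B.
\end{equation}
For $x\in C$ and $y\in Y$, let $g(x,y):=1$ if $x$ has a neighbor in $T\cap U\cap B(y)$, and let $g(x,y):=0$ otherwise. For $y'\in T\setminus U$, choose $\chi_{y'}\in V_U$ equal to $1$ at $y'$ and $0$ on the rest of $T\setminus U$. Define
\begin{equation}\label{eq:separator}
f(x,y):=g(x,y)+\sum_{y'\in T\setminus U}\chi_{y'}(y)\,G(x,y')\,\bigl(1-g(x,y')\bigr).
\end{equation}
\end{enumerate}

Let us check that \eqref{eq:separator} has the required values on an edge $xy$. If $x\in S$, then $x$ has no neighbor in $T$, so all terms vanish. If $y\in T\cap U$, then $g(x,y)=1$ and every $\chi_{y'}(y)$ is zero. If $y\in T\setminus U$, then $f(x,y)=g(x,y)+(1-g(x,y))=1$. We have thus built a separator for every hole, and it remains to bound the loads.

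\begin{claim}\label{claim:left}
Each $x\in X$ has load at most $2|Y|/b$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:left}]
The function $g(x,\cdot)$ is constant on each bucket. So every function $f(x,\cdot)$ arising from \eqref{eq:separator} lies in the span of the bucket indicators and the spaces $V_U$. Also, $x$ belongs to one class per container, so it takes part in at most $2^w+1$ families from Lemma~\ref{lem:sparse}. Its load is therefore at most
\[
\left\lceil\frac{|Y|}b\right\rceil+\lg(2n)\sum_{U\in\cU}t_U+(2^w+1)(6m+1)\le\frac{|Y|}b+O\!\left(\frac{|Y|}{\lg^4n}\right)+2^{6w}.
\]
This is at most $2|Y|/b$, because $|Y|\ge2^D$.
\end{proof}

\begin{claim}\label{claim:right}
Each $y\in Y$ has load at most $2|X|/b$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:right}]
We extend functions on subsets of $X$ by zero, so that $f(\cdot,y)$ is the sum of its restrictions to the classes. The families from Lemma~\ref{lem:sparse} contribute a space of dimension at most
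\[
1+6\delta(|X|+m)\lg(2n)+2^w\Bigl(2^D+6\eta\,(|X|+2^Dm)\lg(2n)\Bigr)=O\!\left(\frac{|X|}{\lg^3n}\right)+n^{o(1)},
\]
where we used $2^w\eta\le\delta\le\lg^{-4}n$. The functions supported on $\Xbad$ form a space of dimension at most $2^{-D}|X|$. It remains to consider \eqref{eq:separator} on $C\setminus\Xbad$ for dense classes $C$.

Take a container $U$, a class $C$ of $U$, a bucket $B$, and a set $A\subseteq B\cap U_C$ with $|A|\le2k$. Consider the functions on $C\setminus\Xbad$ whose value at $x$ depends only on
\[
N(x)\cap\bigl(A\cup(B\cap(U\setminus U_C))\bigr).
\]
By Lemma~\ref{lem:buckets}(ii), this is a subset of $B$ of size at most $3k$. These functions therefore form a space of dimension at most $(6b+1)^{3k}$. Let $W$ be the sum of these spaces over all choices of $U,C,B,A$. Then
\[
\dim W\le2^w\cdot2^D\cdot2^{2D}\cdot(6b+1)^{2k}\cdot(6b+1)^{3k}=2^{O(\lambda D)}=n^{o(1)}.
\]

Now let $C$ be a dense class for some hole, and let $y'\in Y$. By \eqref{eq:trace}, we may take $B=B(y')$ and $A=T\cap B\cap U_C$ above. This shows that the restrictions of $g(\cdot,y')$ and $1-g(\cdot,y')$ to $C\setminus\Xbad$ both lie in $W$. By \eqref{eq:separator}, the restriction of $f(\cdot,y)$ to $C\setminus\Xbad$ lies in
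\[
W+\sum_{y'\in Y}G(\cdot,y')\,W,
\]
where the products are pointwise. This space does not depend on the hole, and its dimension is at most $(|Y|+1)\dim W=n^{o(1)}$. Since $|X|\ge n^{1/3}$, the total load of $y$ is $O(|X|/\lg^3n)$, which is at most $2|X|/b$.
\end{proof}

The two claims complete the proof.
\end{proof}

\section{Generalization to hypergraphs}\label{sec:hyper}

As in \cite{CLT,KPSS}, we reduce hypergraphs to their link graphs.

\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
Let $H$ be a $d$-uniform hypergraph on $[n]$, with $d\ge3$. For each set $A$ of $d-2$ vertices, let $G_A$ be the graph of pairs $\{u,v\}\subseteq[n]\setminus A$ such that $A\cup\{u,v\}\in E(H)$. Independently for each $A$, give each $a\in A$ a uniform value $r_{A,a}\in\F$, and share $s_A:=s-\sum_{a\in A}r_{A,a}$ using a scheme for $G_A$.

Every hyperedge can recover $s$. Now suppose that $I$ contains no hyperedge, and fix $A$. If $A\not\subseteq I$, then $s_A$ is masked by a value that $I$ does not hold. If $A\subseteq I$, then $I\setminus A$ is independent in $G_A$. In both cases, the distribution of what $I$ receives for $A$ does not depend on $s$. Privacy follows from independence over $A$. Counting the values given to one vertex,
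\[
\lss_d(n)\le\binom{n-1}{d-2}\lss(n)+\binom{n-1}{d-3},
\]
and Theorem~\ref{thm:main} finishes the proof.
\end{proof}

\section{Related work and applications}

The closest earlier work on secret sharing is that of Beimel and Farr\`as~\cite{BF}, who obtained shares of size $n^{o(1)}$ for almost all graphs. They use the robust conditional disclosure of secrets of Applebaum, Beimel, Nir, and Peter~\cite{ABNP}, together with the fact that a random graph has only small independent sets. Our work concerns independent sets that are nearly linear in size on both sides, where that approach gives no saving.

Shares of size $n^{o(1)}$ are also possible for every graph if privacy is required only for single vertices and non-adjacent pairs~\cite{LVW}. For arbitrary access structures, Nir~\cite{Nir} recently showed that the worst-case share size of linear schemes is $2^{n/2+o(n)}$. In the other direction, some graphs need shares of size $\Omega(\lg n)$ in every scheme~\cite{vD} and $\Omega(\sqrt n)$ in every linear scheme~\cite{BGP}.

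Linear schemes are equivalent to monotone span programs~\cite{KW,Bei}. Hence Corollary~\ref{cor:hyper} implies that, for fixed $d\ge2$, every monotone Boolean function whose minterms all have size $d$ has a monotone span program of size $n^d/(\lg n)^{3-o(1)}$ over every finite field.

Our overall plan has a precedent in Boolean matrix multiplication. Bansal and Williams~\cite{BW} improved on table lookup by combining it with graph regularity. Abboud, Fischer, Kelley, Lovett, and Meka~\cite{AFKLM} later obtained much larger savings from decompositions into spread graphs.

\section{Further directions}

Theorem~\ref{thm:main} shows that biclique partitions do not determine the worst-case share size of graphs, but the true order is still unknown. We close with three questions.
\begin{itemize}
\item Is $\lss(n)\le n^{1-\Omega(1)}$, or at least $\lss(n)\le n/(\lg n)^{\omega(1)}$? One would like to repeat our argument inside each container. The difficulty is that restoring spreadness there requires splitting $Y$ in a way that depends on the container, whereas our buckets must be common to all containers.
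\item Can the schemes be found in polynomial time? Once found, a scheme is described by a matrix of polynomial size. Unlike the construction of~\cite{KPSS}, however, our proof searches over exponentially many sets.
\item Can the density-aware bounds of~\cite{KPSS} be improved in the same way? Theorem~\ref{thm:main} beats them for edge densities between $(\lg n)^{-2+o(1)}$ and $1/2$, but it says nothing new about sparser graphs.
\end{itemize}

\end{document}
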